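\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,tikz-cd}
\usepackage[colorlinks,linkcolor=gray,citecolor=gray]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{localass}[theorem]{Local Assumption}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bit}[1]{\textbf{\textit{#1}}}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}
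\newcommand{\cI}{\mathcal I}\newcommand{\cK}{\mathcal K}\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}\newcommand{\cV}{\mathcal V}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\QQ}{\mathbb Q}\newcommand{\CC}{\mathbb C}\newcommand{\PP}{\mathbb P}
\newcommand{\K}{\mathsf K}\newcommand{\KTV}{\K^{\mathsf{TV}}_0}\newcommand{\Ktwo}{\K^{(2)}}
\newcommand{\Fun}{\mathsf{Fun}}\newcommand{\Perf}{\mathsf{Perf}}\newcommand{\Sat}{\mathsf{Sat}}
\newcommand{\Mot}{\mathsf{Mot}}\newcommand{\NChow}{\mathsf{NChow}}\newcommand{\HH}{\mathsf{HH}}
\newcommand{\Hom}{\mathsf{Hom}}\newcommand{\End}{\mathsf{End}}\renewcommand{\hom}{\mathsf{hom}}
\newcommand{\fib}{\mathsf{fib}}\newcommand{\cofib}{\mathsf{cofib}}\newcommand{\id}{\mathsf{id}}
\newcommand{\op}{\mathsf{op}}\newcommand{\Pic}{\mathsf{Pic}}\newcommand{\disc}{\mathsf{disc}}
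\newcommand{\Ph}{\mathsf{Ph}}\newcommand{\Ker}{\mathsf{Ker}}\newcommand{\Disc}{\mathsf{Disc}}

\title{Secondary algebraic K-theory is motivic\\ up to phantoms and discriminants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the To\"en--Vezzosi secondary Grothendieck group of a field of characteristic zero, modulo phantom categories, in terms of noncommutative motives. The class of a smooth and proper dg category is determined up to a phantom by its motive together with a discriminant that takes values in a quotient of motivic secondary $\K_1$. The discriminant is nontrivial, so the two definitions of secondary K-theory in the literature are inequivalent.

The main tool is an embedding theorem, valid over any field: every map of motives that preserves Euler forms is realized by a fully faithful functor, after attaching finitely many copies of any prescribed nonzero category to the target. The same method shows that a smooth and proper dg category embeds in the derived category of a smooth projective variety if and only if its motive is a summand of the motive of such a variety.
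\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

\subsection{Overview}

\bit{Secondary algebraic K-theory} has two definitions. The original one, due to To\"en--Vezzosi \cite{TV09}, is built from smooth and proper dg categories and their semiorthogonal decompositions. The later one, due to Hoyois--Scherotzke--Sibilla \cite{HSS17}, is the K-theory of the category of their \bit{noncommutative motives}. The second is the one for which Mazel-Gee--Stern prove a corepresentability theorem \cite{MGS21}. The first is the one that records how categories actually decompose.

In this paper, we identify the information that is lost in passing from the first to the second in degree zero. Over a field of characteristic zero, it consists of exactly two things: the classes of phantom categories, and a discriminant of the Euler form (Theorem \ref{main.K}). This rests on a general principle, that the K-theoretic obstruction to embedding one smooth and proper category in another is stably the only one (Theorem \ref{main.embed}). The principle also shows that geometricity is a property of the motive (Theorem \ref{main.geom}).

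We do not decide whether a phantom can have a nonzero class, and we do not determine which discriminants occur; see \S\ref{sub.questions}.

\subsection{Background and motivation}

Fix a field $k$. A $k$-linear stable category is \bit{saturated} if it is idempotent-complete, smooth, and proper. The group $\KTV(k)$ is generated by the saturated categories, subject to the relation $[\cC]=[\cC_1]+[\cC_2]$ for each semiorthogonal decomposition $\cC=\langle\cC_1,\cC_2\rangle$. It is a ring under tensor product. It goes back to Bondal--Larsen--Lunts \cite{BLL04}, who used it as the target of a motivic measure.

Each saturated category $\cA$ has a motive $U(\cA)$, and morphisms of motives are given by
\[
\Hom(U(\cA),U(\cB))=\K_0(\Fun(\cA,\cB)).
\]
Writing $\Ktwo(k)$ for the motivic secondary K-theory spectrum of \cite{HSS17,MGS21}, we have a comparison homomorphism
\begin{equation}\label{eq.comparison}
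\KTV(k)\longrightarrow\Ktwo_0(k),\qquad[\cA]\longmapsto[U(\cA)].
\end{equation}
Passing to motives is the standard way to show that a class in $\KTV(k)$ is nonzero; see for instance Tabuada's work on Brauer groups \cite{Tab16,Tab20}. The motivic theory has since been extended to all categorical levels by Matsukawa \cite{Mat26}. To go in the other direction, one must produce semiorthogonal decompositions out of identities in K-theory.

One visible difficulty is the existence of \bit{phantoms}, which for us are saturated categories with zero motive. Nonzero phantoms were constructed by Gorchinskiy--Orlov \cite{GO13}, and Krah found one on a rational surface \cite{Kra24}.

A closely related problem is Orlov's question \cite{Orl16} of which saturated categories are \bit{geometric}, i.e.\ embed fully faithfully in $\Perf(X)$ for a smooth projective scheme $X$. Geometricity is known for gluings of geometric categories \cite{Orl16}, for smooth finite-dimensional dg algebras with separable semisimple part \cite{Orl20}, and for smooth proper Deligne--Mumford stacks in characteristic zero \cite{BLS16}.

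The closest earlier work to ours is Efimov's theory of the Wall finiteness obstruction \cite{Efi23}. He proves that a saturated category whose motive is a summand of some $U(k)^{\oplus n}$ embeds in a category with a full exceptional collection. We take from him the idea of applying Thomason's classification of dense subcategories to categories of bimodules. What we add is a way to embed into a prescribed category, with a prescribed class, using prescribed building blocks. This control is what yields relations in $\KTV(k)$.

\subsection{Main results}

Every functor between saturated categories has a right adjoint. Passing to right adjoints gives a contravariant operation $x\mapsto x^*$ on morphisms of motives. We call $x$ an \bit{isometry} if $x^*x=1$; it need not be invertible. The class of a fully faithful functor is an isometry. Our first result is a stable converse.

\begin{mainthm}[Theorem \ref{thm.embed}]\label{main.embed}
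Let $\cA$, $\cC$, and $\cQ$ be saturated categories over any field, with $\cQ\neq0$, and let $x\colon U(\cA)\to U(\cC)$ be an isometry. Then there exist
\begin{enumerate}
\item a saturated category $\cC'$ with a semiorthogonal decomposition whose components are $\cC$ and finitely many copies of $\cQ$, and
\item a fully faithful functor $\cA\to\cC'$ whose class is the composite $U(\cA)\xrightarrow{x}U(\cC)\to U(\cC')$.
\end{enumerate}
\end{mainthm}

For example, take $\cQ=\Perf(k)$. Then every numerically exceptional sequence in $\K_0(\cC)$ is represented by an exceptional collection, after finitely many exceptional objects have been attached to $\cC$. If instead $\cQ$ is a phantom, then the attachments do not change the motive.

Say that a class $\mathscr T$ of saturated categories is \bit{closed} if, for every semiorthogonal decomposition $\cC=\langle\cC_1,\cC_2\rangle$ of a saturated category, $\cC$ belongs to $\mathscr T$ exactly when both $\cC_1$ and $\cC_2$ do. Our second result says that membership in a closed class depends only on the motive.

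\begin{mainthm}[Theorem \ref{thm.closed}, Corollary \ref{cor.geom}, and Theorem \ref{thm.finite}]\label{main.geom}
Let $\cA$ be a saturated category.
\begin{enumerate}
\item Let $\mathscr T$ be a closed class with a nonzero member. Then $\cA\in\mathscr T$ if and only if $U(\cA)$ is a retract of $U(\cC)$ for some $\cC\in\mathscr T$.
\item The category $\cA$ is geometric if and only if $U(\cA)$ is a retract of the motive of a smooth projective scheme.
\item In characteristic zero, suppose that $\cA=\Perf(\cR)=\mathsf D^b(\mathsf{coh}\,\cR)$ for a coherent sheaf of algebras $\cR$ on a projective scheme. Then $\cA$ is geometric.
\end{enumerate}
\end{mainthm}

We now turn to secondary K-theory. Write $\Ker(k)$ for the kernel of \eqref{eq.comparison}. Every element of $\Ker(k)$ has the form $[\cC]-[\cA]$, where there is an isomorphism $u\colon U(\cA)\to U(\cC)$. The automorphism $u^*u$ compares the two Euler forms, and we define the \bit{discriminant}
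\[
\disc([\cC]-[\cA]):=[u^*u]\ \in\ \Disc(k):=\Ktwo_1(k)\big/\{[a]+[a^*]\}.
\]
Write $\Ph(k)\subseteq\KTV(k)$ for the set of classes of phantoms. The following is our main result.

\begin{mainthm}[Theorem \ref{thm.K}]\label{main.K}
Let $k$ have characteristic zero. Then $\Ph(k)$ is an ideal, and the sequence
\[
0\longrightarrow\Ph(k)\longrightarrow\Ker(k)\xrightarrow{\ \disc\ }\Disc(k)
\]
is exact. Moreover, $\Ker(k)^2\subseteq\Ph(k)$.
\end{mainthm}

So the motive and the discriminant are complete invariants of a class in $\KTV(k)$ modulo phantoms. In particular, a homomorphism from $\KTV(k)$ to a reduced ring depends only on motives if and only if it annihilates phantoms.

The theorem is effective in both directions, as one already sees for curves. We write $[X]:=[\Perf(X)]$ and $U(X):=U(\Perf(X))$.

\begin{mainthm}[Theorems \ref{thm.nontrivial} and \ref{thm.trivial}, and Example \ref{ex.split}]\label{main.curves}
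Let $k=\CC$.
\begin{enumerate}
\item There are curves $C$ and $C'$ of genus two such that $U(C)\cong U(C')$ but $[C']-[C]\notin\Ph(\CC)$. In particular, the comparison map \eqref{eq.comparison} is not injective.
\item There are a curve $C$ of genus two and an elliptic curve $E$ with $[C]+2-2[E]\in\Ph(\CC)$.
\item For every connected smooth projective curve $C$, there is a geometric category $\cN$ such that $[C]=2+[\cN]$, $\K_0(\cN)\cong\Pic^0(C)$, and $\HH_0(\cN)=0$.
\end{enumerate}
\end{mainthm}

\subsection{Questions and further directions}\label{sub.questions}

Nothing in this subsection is used below.

\subsubsection{The classes of phantoms}
We do not know whether $\Ph(k)=0$. If it is, then Theorem \ref{main.K} describes $\KTV(k)$ entirely in terms of motives. Our construction gives no control on the phantom that it produces.

\subsubsection{The image of the discriminant}
The simplest instance asks whether a saturated category with motive $U(k)^{\oplus n}$ can have an Euler matrix of determinant $-1$. This is a dg form of the Cartan determinant problem, discussed in \cite{LSZ26}.

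\subsubsection{Positive characteristic and higher degrees}
The proof of Theorem \ref{main.K} uses the characteristic only to obtain one nonzero phantom whose class vanishes (Lemma \ref{lem.krah}). It therefore applies over any field that has such a phantom. In higher degrees, the form of the discriminant suggests comparing the To\"en--Vezzosi spectrum, relative to phantoms, with the homotopy fixed points of the $\ZZ$-action on $\Ktwo(k)$ given by passage to adjoints. This would bear on the secondary $S_\bullet$-construction sought in \cite{MGS21}.

\subsection{Outline}

\begin{itemize}
\item[\S\ref{sec.prelim}:] We recall saturated categories and their motives, and we construct the discriminant.
\item[\S\ref{sec.embed}:] We prove Theorems \ref{main.embed} and \ref{main.geom}.
\item[\S\ref{sec.K}:] We prove Theorems \ref{main.K} and \ref{main.curves}.
\end{itemize}

\subsection{Notation and conventions}

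\begin{itemize}
\item The symbols $\cA,\cB,\cC,\ldots$ denote small idempotent-complete $k$-linear stable $\infty$-categories, or equivalently dg categories up to Morita equivalence. We simply call these categories. Functors between them are $k$-linear and exact, and we identify equivalent categories.
\item We write $\hom$ for mapping complexes, and $F^L$ and $F^R$ for the adjoints of a functor $F$. Pullbacks, pushouts, and tensor products are derived.
\item The ground field $k$ is arbitrary unless we say otherwise. We abbreviate $U(\Perf(k))$ to $U(k)$.
\end{itemize}

\section{Saturated categories and their motives}\label{sec.prelim}

In this section, we collect the facts that we need about saturated categories (\S\ref{sub.sat}) and motives (\S\ref{sub.mot}), and we construct the discriminant (\S\ref{sub.disc}).

\subsection{Saturated categories}\label{sub.sat}

In this subsection, we recall how saturated categories are glued.

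\begin{observation}\label{obs.standard}
We use the following standard facts without further comment.
\begin{enumerate}
\item For saturated $\cA$ and $\cB$, the category $\Fun(\cA,\cB)\simeq\cA^\op\otimes\cB$ is generated as a thick subcategory by the functors $\hom(a,-)\otimes b$. Every functor $\cA\to\cB$ has both adjoints \cite{Toe07,TVa07}.
\item The components of a semiorthogonal decomposition of a saturated category are saturated. Conversely, a proper category with a semiorthogonal decomposition into saturated components is saturated \cite{LS14,Orl16}.
\end{enumerate}
In particular, a fully faithful functor between saturated categories is the inclusion of a semiorthogonal component.
\end{observation}

\begin{definition}
Let $\cC_1\xrightarrow{a}\cB\xleftarrow{b}\cC_2$ be functors between saturated categories. Their \bit{gluing} $a\downarrow b$ is the category of triples $(c_1,c_2,\alpha)$, where $c_i\in\cC_i$ and $\alpha\colon a(c_1)\to b(c_2)$. Its mapping complexes are
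\begin{equation}\label{eq.hom}
\hom\big((c_1,c_2,\alpha),(c_1',c_2',\alpha')\big)\simeq\hom(c_1,c_1')\times_{\hom(ac_1,\,bc_2')}\hom(c_2,c_2').
\end{equation}
We write $p_1,p_2$ for the projections to $\cC_1,\cC_2$, and we put $i_1(c):=(c,0,0)$ and $i_2(c):=(0,c,0)$.
\end{definition}

\begin{observation}\label{obs.gluing}
By \eqref{eq.hom}, the category $a\downarrow b$ is proper, the functors $i_1$ and $i_2$ are fully faithful, and
\[
i_2^R\simeq p_2,\qquad i_1^R\simeq\fib(p_1\to a^Rb\,p_2).
\]
There is a cofiber sequence $i_2p_2\to\id\to i_1p_1$. So $a\downarrow b$ has a semiorthogonal decomposition with components $\cC_1$ and $\cC_2$, and it is saturated.
\end{observation}

\subsection{Motives}\label{sub.mot}

In this subsection, we describe the effect of adjoints and of gluing on motives.

\begin{definition}
The additive category $\mathsf M$ has an object $U(\cA)$ for each saturated category $\cA$, and morphisms $\Hom(U(\cA),U(\cB)):=\K_0(\Fun(\cA,\cB))$. Direct sums are given by products of categories. The idempotent completion of $\mathsf M$ is the category $\NChow$ of \bit{noncommutative Chow motives}.

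Every morphism in $\mathsf M$ is the class $[F]$ of a functor $F$. We call $F$ \bit{null} if $[F]=0$.
\end{definition}

\begin{observation}\label{obs.star}
Passage to right adjoints is an exact equivalence $\Fun(\cA,\cB)^\op\simeq\Fun(\cB,\cA)$. So the formula $[F]^*:=[F^R]$ defines additive bijections
\[
\Hom(U(\cA),U(\cB))\longrightarrow\Hom(U(\cB),U(\cA)),
\]
which satisfy $(xy)^*=y^*x^*$ and $1^*=1$ and are compatible with tensor products. This operation is generally not an involution. For $e,e'\in\K_0(\cC)=\Hom(U(k),U(\cC))$, the integer $e^*e'$ is the Euler pairing $\chi(e,e')$.
\end{observation}

\begin{observation}\label{obs.gram}
Suppose that $\cC$ has a semiorthogonal decomposition with components $\cC_1$ and $\cC_2$. The inclusions give an isomorphism $u\colon U(\cC_1\times\cC_2)\to U(\cC)$, and $u^*u$ is block unitriangular. For a gluing $a\downarrow b$, Observation \ref{obs.gluing} gives
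\[
[i_1][p_1]+[i_2][p_2]=1,\qquad[i_2]^*=[p_2],\qquad[i_1]^*=[p_1]-[a]^*[b][p_2].
\]
In particular, $[i_2]^*[i_1]=0$ and $[i_1]^*[i_2]=-[a]^*[b]$. Taking $a=\id$, we can make the latter equal to any prescribed morphism $U(\cC_2)\to U(\cC_1)$.
\end{observation}

\subsection{The discriminant}\label{sub.disc}

In this subsection, we express the first two motivic secondary K-groups in terms of $\mathsf M$, and we show that the discriminant is well defined.

\begin{observation}\label{obs.Ktwo}
Let $\Sat$ be the stable 2-category of saturated categories. In the notation of \cite{MGS21}, we have $\Ktwo(k)=\K(\Mot(\Sat)^\omega)$. By \cite[Theorem A]{MGS21}, the spectrum of maps in $\Mot(\Sat)$ from the motive of $\cA$ to that of $\cB$ is the connective K-theory spectrum of $\Fun(\cA,\cB)$. Hence $\Mot(\Sat)^\omega$ is a filtered union of categories of perfect modules over the connective ring spectra $\K(\Fun(\cA,\cA))$.

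For a connective ring spectrum $R$ and $i=0,1$, we have $\K_i(R)\cong\K_i(\pi_0R)$. Therefore
\[
\Ktwo_i(k)\cong\K_i(\NChow)\cong\varinjlim_\cA\K_i(\End(U(\cA)))\qquad(i=0,1).
\]
\end{observation}

\begin{definition}
A \bit{transvection} of $U(\cA)$ is an automorphism of the form $1-yw$, where $w\colon U(\cA)\to U(\cB)$ and $y\colon U(\cB)\to U(\cA)$ satisfy $wy=0$.
\end{definition}

\begin{observation}\label{obs.K1}
Observation \ref{obs.Ktwo} and the usual descriptions of $\K_0$ and $\K_1$ of a ring have the following consequences.
\begin{enumerate}
\item The motives $U(\cA)$ and $U(\cC)$ have the same class in $\Ktwo_0(k)$ if and only if $U(\cA\times\cB)\cong U(\cC\times\cB)$ for some saturated $\cB$.
\item Every element of $\Ktwo_1(k)$ is the class $[a]$ of an automorphism $a$ of some $U(\cA)$.
\item If $[a]=0$, then for some saturated $\cB$ the automorphism $a\oplus1$ of $U(\cA\times\cB)$ is a product of transvections. Indeed, elementary matrices are transvections.
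\end{enumerate}
The formula $[a]\mapsto[a^*]$ defines an automorphism of $\Ktwo_1(k)$. So the elements $[a]+[a^*]$ form a subgroup, and we write $\Disc(k)$ for the quotient.
\end{observation}

\begin{notation}
For an isomorphism $u$ in $\mathsf M$, we write $\delta(u):=[u^*u]\in\Ktwo_1(k)$.
\end{notation}

\begin{lemma}\label{lem.disc}
There is a unique homomorphism $\disc\colon\Ker(k)\to\Disc(k)$ that carries $[\cC]-[\cA]$ to the image of $\delta(u)$ for every isomorphism $u\colon U(\cA)\to U(\cC)$.
\end{lemma}

\begin{proof}
The function $\delta$ is additive for direct sums. It is also additive for composition, because
\[
(vu)^*vu=\big(u^*(v^*v)(u^*)^{-1}\big)(u^*u).
\]
For an automorphism $a$ we have $\delta(a)=[a]+[a^*]$. So the image of $\delta(u)$ in $\Disc(k)$ depends only on the pair $(\cA,\cC)$; call it $d(\cA,\cC)$.

Write $\cA\approx\cC$ if $U(\cA)\cong U(\cC)$ and $d(\cA,\cC)=0$. This is an equivalence relation compatible with products. By Observation \ref{obs.gram}, it relates a saturated category to the product of the components of any semiorthogonal decomposition. So $\KTV(k)$ maps to the group completion of the monoid of $\approx$-classes. It follows that if $[\cA]=[\cC]$, then $\cA\times\cB\approx\cC\times\cB$ for some $\cB$.

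Now suppose that $[\cC]-[\cA]=[\cC']-[\cA']$, where $U(\cA)\cong U(\cC)$ and $U(\cA')\cong U(\cC')$. Then $[\cA\times\cC']=[\cC\times\cA']$, and so
\[
d(\cA,\cC)-d(\cA',\cC')=d(\cA\times\cC',\cC\times\cA')=0.
\]
By Observation \ref{obs.K1}(1), every element of $\Ker(k)$ has the required form.
\end{proof}

\section{From motives to embeddings}\label{sec.embed}

In this section, we prove Theorem \ref{main.embed} (\S\ref{sub.isom}) and Theorem \ref{main.geom} (\S\ref{sub.geom}). There are two ingredients. In \S\ref{sub.factor}, we show that null functors factor through iterated gluings of any nonzero category. In \S\ref{sub.retract}, we show that one gluing turns a retraction into a fully faithful functor.

\subsection{Factorizations}\label{sub.factor}

In this subsection, we convert identities in $\K_0$ into factorizations of functors. We use the following theorem of Thomason. A strictly full triangulated subcategory is \bit{dense} if every object of the ambient category is a retract of one of its objects.

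\begin{theorem}[{\cite[Theorem 2.1]{Tho97}}]\label{thm.thomason}
Let $\cI$ be a dense triangulated subcategory of an essentially small triangulated category $\mathcal D$. An object of $\mathcal D$ belongs to $\cI$ if and only if its class lies in the image of $\K_0(\cI)\to\K_0(\mathcal D)$.
\end{theorem}

\begin{lemma}\label{lem.cones}
Let $\cA\xrightarrow{f_j}\cE_j\xrightarrow{g_j}\cB$ be functors between saturated categories for $j=1,2$, and let $\theta\colon g_1f_1\to g_2f_2$ be a natural transformation. Then $\cofib(\theta)$ factors as
\[
\cA\xrightarrow{\ f\ }g_1\downarrow g_2\xrightarrow{\ g\ }\cB.
\]
If $f_1$, $f_2$, $g_1$, and $g_2$ are null, then so are $f$ and $g$.
\end{lemma}

\begin{proof}
Put $f(a):=(f_1a,f_2a,\theta_a)$ and $g(e_1,e_2,\alpha):=\cofib(\alpha)$. Then $gf\simeq\cofib(\theta)$. Moreover,
\[
[f]=[i_1][f_1]+[i_2][f_2],\qquad[g]=[g_2][p_2]-[g_1][p_1].\qedhere
\]
\end{proof}

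\begin{definition}
A saturated category is \bit{built from $\cQ$} if it has a semiorthogonal decomposition into finitely many (possibly zero) copies of $\cQ$.
\end{definition}

\begin{proposition}\label{prop.factor}
Let $\cA$, $\cB$, and $\cQ$ be saturated, with $\cQ\neq0$. Every null functor $\cA\to\cB$ factors as $\cA\xrightarrow{f}\cE\xrightarrow{g}\cB$, where $\cE$ is built from $\cQ$ and both $f$ and $g$ are null.
\end{proposition}

\begin{proof}
Let $\cI\subseteq\Fun(\cA,\cB)$ consist of the functors that admit such a factorization. It contains zero and is closed under shifts, and it is closed under cofibers by Lemma \ref{lem.cones}.

We claim that $\cI$ is dense. Choose a nonzero object $q\in\cQ$. For $a\in\cA$ and $b\in\cB$, the functors
\[
f:=\hom(a,-)\otimes(q\oplus q[1])\colon\cA\to\cQ,\qquad g:=\hom(q,-)\otimes(b\oplus b[1])\colon\cQ\to\cB
\]
are null. Since $k$ is a retract of $\hom(q,q)$, the functor $\hom(a,-)\otimes b$ is a retract of $gf\in\cI$. The retracts of objects of $\cI$ form a thick subcategory, and it contains a set of generators. This proves the claim.

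All objects of $\cI$ are null. So by Theorem \ref{thm.thomason}, $\cI$ consists of exactly the null functors.
\end{proof}

\subsection{From retractions to embeddings}\label{sub.retract}

In this subsection, we give the central construction of the paper.

\begin{notation}\label{notn.J}
Let $\cA\xrightarrow{F}\cC\xrightarrow{r}\cA$ be functors between saturated categories, with an equivalence $rF\simeq\id_\cA$. The counit of the adjunction $F\dashv F^R$ gives a natural transformation
\[
\kappa\colon F^R\simeq rFF^R\longrightarrow r.
\]
We write $J:=\fib(\kappa)\colon\cC\to\cA$. If $\eta\colon\id_\cA\to F^RF$ is the unit, then by the triangle identity the composite $\kappa F\circ\eta$ is the given equivalence $\id_\cA\simeq rF$. So the composite $JF\to F^RF\to\cofib(\eta)$ is an equivalence.
\end{notation}

Thus $J$ measures the failure of $F$ to be fully faithful. We can correct this failure by attaching any category through which $J$ factors.

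\begin{proposition}\label{prop.retract}
In the situation of Notation \ref{notn.J}, suppose that $J\simeq gf$ for functors $\cC\xrightarrow{f}\cE\xrightarrow{g}\cA$ with $\cE$ saturated. Then there are a functor $N\colon\cC\to\cE$ and a fully faithful functor
\[
F'\colon\cA\longrightarrow\id_\cE\downarrow N
\]
such that $p_1F'\simeq g^L$ and $p_2F'\simeq F$.
\end{proposition}

\begin{proof}
Write $V:=g^L\colon\cA\to\cE$. The equivalence $J\simeq gf$ is adjoint to a transformation $VJ\to f$. Define $N$ by the pushout square on the left of the following map of cofiber sequences:
\[
\begin{tikzcd}
VJ\arrow{r}\arrow{d}&VF^R\arrow{r}{V\kappa}\arrow{d}{\lambda}&Vr\arrow[equal]{d}\\
f\arrow{r}&N\arrow{r}&Vr.
\end{tikzcd}
\]
Let $\alpha$ be the composite
\[
\alpha\colon V\xrightarrow{\ V\eta\ }VF^RF\xrightarrow{\ \lambda F\ }NF,
\]
and put $F'(a):=(Va,Fa,\alpha_a)$. The composite of $\alpha$ with $NF\to VrF$ is an equivalence. So the composite $fF\to NF\to\cofib(\alpha)$ is an equivalence.

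Let $\mu\colon F^R\to gN$ be adjoint to $\lambda$. By \eqref{eq.hom}, for $a,b\in\cA$ we have
\[
\hom(F'a,F'b)\simeq\hom(Va,Vb)\times_{\hom(Va,NFb)}\hom(Fa,Fb).
\]
The first leg of this pullback is composition with $\alpha_b$. The second leg carries $\psi\colon Fa\to Fb$ to $N(\psi)\circ\alpha_a$. By naturality of $\lambda$, this equals $\lambda_{Fb}\circ V(\bar\psi)$, where $\bar\psi\colon a\to F^RFb$ is adjoint to $\psi$. So under the adjunctions $V\dashv g$ and $F\dashv F^R$, the map $\hom(a,b)\to\hom(F'a,F'b)$ is obtained by applying $\hom(a,-)$ to the map from $b$ to the pullback determined by the square
\begin{equation}\label{eq.square}
\begin{tikzcd}
\id_\cA\arrow{r}{\eta}\arrow{d}&F^RF\arrow{d}{\mu F}\\
gV\arrow{r}{g\alpha}&gNF.
\end{tikzcd}
\end{equation}
Here the left vertical map is the unit.

It remains to show that \eqref{eq.square} is a pullback, i.e.\ that it induces an equivalence on horizontal cofibers. We have identified these cofibers with $JF$ and $gfF$, through the maps $J\to F^R$ and $f\to N$. By the construction of $N$, the restriction of $\mu$ along $J\to F^R$ is the composite $J\simeq gf\to gN$. So the induced map on cofibers is the equivalence $JF\simeq gfF$.
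\end{proof}

\begin{corollary}\label{cor.double}
If $\cA$ is a retract of $\cC$ (both being saturated), then $\cA$ embeds fully faithfully in a gluing of two copies of $\cC$.
\end{corollary}

\begin{proof}
Apply Proposition \ref{prop.retract} with $\cE=\cC$, $f=\id_\cC$, and $g=J$.
\end{proof}

\subsection{From isometries to embeddings}\label{sub.isom}

In this subsection, we prove Theorem \ref{main.embed}.

\begin{theorem}\label{thm.embed}
Let $\cA$, $\cC$, and $\cQ$ be saturated, with $\cQ\neq0$, and let $x\colon U(\cA)\to U(\cC)$ satisfy $x^*x=1$. Then there is a saturated category $\cC'$ with a semiorthogonal decomposition into $\cC$ and finitely many copies of $\cQ$, and there is a fully faithful functor $F'\colon\cA\to\cC'$ with $[F']=[\iota]x$. Here $\iota\colon\cC\to\cC'$ denotes the inclusion.
\end{theorem}

\begin{proof}
Choose a functor $F\colon\cA\to\cC$ with $[F]=x$. We first enlarge $\cC$ so that $F$ acquires a retraction, and then apply Proposition \ref{prop.retract}.

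Since $x^*x=1$, the cofiber of the unit $\id_\cA\to F^RF$ is null. By Proposition \ref{prop.factor}, we obtain a cofiber sequence
\[
\id_\cA\longrightarrow F^RF\xrightarrow{\ \theta\ }g_1f_1,
\]
where $\cA\xrightarrow{f_1}\cE_1\xrightarrow{g_1}\cA$ are null and $\cE_1$ is built from $\cQ$. Put $\cC_1:=F^R\downarrow g_1$, and define $\cA\xrightarrow{F_1}\cC_1\xrightarrow{r}\cA$ by
\[
F_1(a):=(Fa,f_1a,\theta_a),\qquad r(c,e,\alpha):=\fib(\alpha).
\]
Then $rF_1\simeq\id_\cA$.

Write $i\colon\cC\to\cC_1$ and $p\colon\cC_1\to\cC$ for the inclusion and the projection. Since $f_1$ and $g_1$ are null, Observation \ref{obs.gram} gives
\[
[F_1]=[i]x,\qquad[i]^*=[p],\qquad[r]=x^*[p].
\]
Hence $[F_1]^*=x^*[i]^*=[r]$. That is, the functor $J=\fib(F_1^R\to r)$ of Notation \ref{notn.J} is null.

By Proposition \ref{prop.factor} again, $J$ factors as a composite $\cC_1\xrightarrow{f_2}\cE_2\xrightarrow{g_2}\cA$ of null functors, with $\cE_2$ built from $\cQ$. Proposition \ref{prop.retract} now provides a gluing $\cC'$ of $\cE_2$ and $\cC_1$, and a fully faithful functor $F'\colon\cA\to\cC'$ with components $g_2^L$ and $F_1$. The functor $g_2^L$ is null, because $[g_2^L]^*=[g_2]=0$. So $[F']$ is the image of $[F_1]=[i]x$ under the inclusion of $\cC_1$ in $\cC'$.
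\end{proof}

\subsection{From motives to geometricity}\label{sub.geom}

In this subsection, we prove Theorem \ref{main.geom}.

\begin{theorem}\label{thm.closed}
Let $\mathscr T$ be a closed class of saturated categories with a nonzero member. If $\cA$ is saturated and $U(\cA)$ is a retract of $U(\cC)$ for some $\cC\in\mathscr T$, then $\cA\in\mathscr T$.
\end{theorem}

\begin{proof}
Let $\cI\subseteq\Fun(\cA,\cA)$ consist of the functors that factor through a member of $\mathscr T$. This is a triangulated subcategory by Lemma \ref{lem.cones}. It contains all null functors by Proposition \ref{prop.factor}. So it contains $G\oplus G[1]$ for every $G$, and it is dense.

By hypothesis, $[\id_\cA]=[gf]$ for some functors $\cA\xrightarrow{f}\cC\xrightarrow{g}\cA$. Theorem \ref{thm.thomason} gives $\id_\cA\in\cI$, so that $\cA$ is a retract of a member of $\mathscr T$. By Corollary \ref{cor.double}, it is a semiorthogonal component of a member of $\mathscr T$.
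\end{proof}

\begin{corollary}\label{cor.geom}
A saturated category is geometric if and only if its motive is a retract of $U(X)$ for some smooth projective scheme $X$.
\end{corollary}

\begin{proof}
Orlov proves that a proper category with a semiorthogonal decomposition into geometric components is geometric \cite[Theorems 4.11 and 4.15]{Orl16}. So the geometric saturated categories form a closed class, and Theorem \ref{thm.closed} applies. The converse is clear.
\end{proof}

The criterion can be checked by d\'evissage, as in the following application.

\begin{theorem}\label{thm.finite}
Let $X$ be a projective scheme over a field $k$ of characteristic zero, and let $\cR$ be a coherent sheaf of $\cO_X$-algebras. Suppose that $\cA:=\Perf(\cR)$ is saturated and coincides with $\mathsf D^b(\mathsf{coh}\,\cR)$. Then $\cA$ is geometric.
\end{theorem}

\begin{proof}
Put $\Lambda:=\cR^\op\boxtimes\cR$, a coherent sheaf of algebras on $X\times X$. A bounded complex $M$ of coherent $\Lambda$-modules defines an integral transform $\Phi_M\colon\cA\to\cA$, since $X$ is proper and $\Perf(\cR)=\mathsf D^b(\mathsf{coh}\,\cR)$. This gives a homomorphism
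\[
\K_0(\mathsf{coh}\,\Lambda)\longrightarrow\End(U(\cA))
\]
that carries the diagonal bimodule to $1$. We will show that its source is generated by the classes of complexes $M$ for which $\Phi_M$ factors through $\Perf(Y)$ for some smooth projective $Y$. It follows that $U(\cA)$ is a retract of a finite sum of motives $U(Y)$, and we conclude by Corollary \ref{cor.geom}.

Let $z\in X\times X$ be a point, with residue field $K$ and reduced closure $Z$, and let $S$ be a simple module over $\Lambda\otimes K$. By noetherian induction and the localization sequence for $\K_0$ of abelian categories, it suffices to construct such a complex $M$ that is supported on $Z$ and has stalk $S$ at $z$.

Write $\Lambda\otimes K=R_1^\op\otimes_KR_2$, where $R_1$ and $R_2$ are the pullbacks of $\cR$ along the two projections. Since $S$ is simple, the right action of $R_2$ on $S$ factors through a simple quotient $B$. Let $L$ be the center of $B$, a finite extension of $K$, and let $P$ be the Severi--Brauer variety of $B$ over $L$. It carries a vector bundle $\cV$ with a right $B$-action such that
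\[
\mathsf R\Gamma(P,\cV^\vee\otimes\cV)\simeq B
\]
as a bimodule \cite[\S8.4]{Qui73}. Then $\cV$ is a right $R_2$-module, the bundle $S\otimes_B\cV^\vee$ is a left $R_1$-module, and
\[
\mathsf R\Gamma\big(P,(S\otimes_B\cV^\vee)\otimes\cV\big)\simeq S.
\]

The scheme $P$ is smooth and projective over $K$. By resolution of singularities, it is the generic fiber of a morphism $Y\to Z$ with $Y$ smooth and projective over $k$. Write $q=(q_1,q_2)\colon Y\to X\times X$ for the resulting map. Extend $S\otimes_B\cV^\vee$ to a coherent left $q_1^*\cR$-module $\cG$ on $Y$, and extend $\cV$ to a coherent right $q_2^*\cR$-module $\cF$ on $Y$. Put
\[
M:=q_*(\cG\otimes_{\cO_Y}\cF).
\]
This complex is bounded and coherent, because $Y$ is smooth and proper. It is supported on $Z$, and its stalk at $z$ is $S$. Finally, by the projection formula, $\Phi_M$ is the composite
\[
\cA\xrightarrow{\ q_1^*(-)\otimes_{q_1^*\cR}\cG\ }\Perf(Y)\xrightarrow{\ q_{2*}(-\otimes_{\cO_Y}\cF)\ }\cA.\qedhere
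\]
\end{proof}

\section{From motives to secondary K-theory}\label{sec.K}

In this section, we prove Theorem \ref{main.K} (\S\ref{sub.main}) and Theorem \ref{main.curves}. We first show that isometries give relations in $\KTV(k)$ (\S\ref{sub.complement}). We then show that an Euler form can be changed by transvections without changing the class (\S\ref{sub.transv}). Curves are treated in \S\ref{sub.curves}.

\begin{localass}
Throughout this section, $k$ has characteristic zero.
\end{localass}

\subsection{Orthogonal complements}\label{sub.complement}

In this subsection, we apply Theorem \ref{thm.embed} with a phantom as the building block.

\begin{lemma}\label{lem.krah}
There is a nonzero phantom $\cK$ with $[\cK]=0$ in $\KTV(k)$.
\end{lemma}

\begin{proof}
Krah exhibits thirteen line bundles on the blow-up $X$ of $\PP^2_\CC$ at ten general points that form an exceptional collection which is not full \cite[Theorem 1.1]{Kra24}. These line bundles are defined on the universal blow-up, over the space of ten distinct points of $\PP^2_\QQ$.

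Being exceptional is an open condition on this irreducible base, and being full is an open condition on the locus where the collection is exceptional. So the collection is exceptional on a dense open set, and it is full at no point of that set. We may therefore choose the ten points to be rational, and then extend scalars to $k$.

Let $\cK\neq0$ be the orthogonal of the collection. The surface $X$ also has a full exceptional collection of length thirteen. So $[\cK]=13-13=0$, and $U(\cK)$ is the cokernel of a split monomorphism $U(k)^{\oplus13}\to U(k)^{\oplus13}$. Such a map is a left-invertible square integer matrix, so it is invertible.
\end{proof}

\begin{proposition}\label{prop.complement}
Let $x\colon U(\cA)\to U(\cC)$ be an isometry. Then there are a saturated category $\cN$ and an isometry $j\colon U(\cN)\to U(\cC)$ such that
\begin{enumerate}
\item $[\cC]=[\cA]+[\cN]$ in $\KTV(k)$, and
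\item $x^*j=0$, and $(x,j)\colon U(\cA)\oplus U(\cN)\to U(\cC)$ is an isomorphism.
\end{enumerate}
In particular, $j$ is a kernel of $x^*$.
\end{proposition}

\begin{proof}
Apply Theorem \ref{thm.embed} with $\cQ=\cK$, to obtain $\iota\colon\cC\to\cC'$ and $F'\colon\cA\to\cC'$. By Lemma \ref{lem.krah}, we have $[\cC']=[\cC]$, and the isometry $[\iota]$ is an isomorphism. So $[\iota]^*=[\iota]^{-1}$.

Let $\cN\subseteq\cC'$ be the right orthogonal of $F'(\cA)$, and let $j$ be the class of its inclusion followed by $[\iota]^{-1}$. The assertions follow from the semiorthogonal decomposition of $\cC'$ into $\cN$ and $F'(\cA)$.
\end{proof}

\subsection{Transvections}\label{sub.transv}

In this subsection, we realize elementary changes of an Euler form. This is related to Orlov's realization of all matrices in $\mathsf{SL}_n(\ZZ)$ as Euler matrices by means of twisted tensor products \cite{Orl23}. Here the motive is arbitrary, and we also keep track of the class in $\KTV(k)$.

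\begin{proposition}\label{prop.transv}
Let $b$ be an automorphism of $U(\cA)$ that is a product of transvections. Then there are a saturated category $\cA'$ and an isomorphism $v\colon U(\cA)\to U(\cA')$ such that
\[
v^*v=b\qquad\text{and}\qquad[\cA']=[\cA]\in\KTV(k).
\]
\end{proposition}

\begin{proof}
Suppose that $(\cA_0,v_0)$ is a solution for $b_0$, and let $1-yw$ be a transvection. Then
\[
b_0(1-yw)=v_0^*\big(1-(v_0y)(wv_0^{-1})\big)v_0,
\]
and the middle factor is a transvection of $U(\cA_0)$. So by induction we may assume that $b=1-yw$, where $w\colon U(\cA)\to U(\cB)$ and $y\colon U(\cB)\to U(\cA)$ satisfy $wy=0$.

By Observation \ref{obs.star}, there is a morphism $t\colon U(\cB)\to U(\cA)$ with $t^*=w$. By Observation \ref{obs.gram}, there is a gluing $\cE$ of $\cA$ and $\cB$ whose inclusions have classes $e_1,e_2$ satisfying
\[
e_1^*e_1=1,\qquad e_2^*e_2=1,\qquad e_2^*e_1=0,\qquad e_1^*e_2=y-t.
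\]
Put $x:=e_1t+e_2\colon U(\cB)\to U(\cE)$. We compute that
\[
x^*e_1=w,\qquad e_1^*x=y,\qquad x^*x=t^*e_1^*x+e_2^*x=wy+1=1.
\]
So $x$ is an isometry. Let $\cA'$ and $j\colon U(\cA')\to U(\cE)$ be given by Proposition \ref{prop.complement}. Then $[\cA']=[\cE]-[\cB]=[\cA]$.

Put $s:=e_1-xw\colon U(\cA)\to U(\cE)$. Then $x^*s=0$, and $(s,x)$ is an isomorphism because $(e_1,e_2)$ is. So $s$ is also a kernel of $x^*$, and $s=jv$ for an isomorphism $v$. Finally,
\[
v^*v=v^*j^*jv=s^*s=e_1^*s-w^*x^*s=1-yw.\qedhere
\]
\end{proof}

As a first consequence, we can split off sequences of classes that are not numerically exceptional.

\begin{corollary}\label{cor.split}
Let $\cC$ be saturated, and let $e_1,\ldots,e_n\in\K_0(\cC)$ satisfy $\det(\chi(e_i,e_j))=1$. Then there is a saturated category $\cN$ such that
\[
[\cC]=n+[\cN]\qquad\text{and}\qquad U(\cC)\cong U(k)^{\oplus n}\oplus U(\cN).
\]
Moreover, $\K_0(\cN)\cong\{c\in\K_0(\cC):\chi(e_i,c)=0\text{ for all }i\}$.
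\end{corollary}

\begin{proof}
The classes $e_i$ define a morphism $e\colon U(k)^{\oplus n}\to U(\cC)$. The matrix $e^*e$ lies in $\mathsf{SL}_n(\ZZ)$, so it is a product of elementary matrices. Proposition \ref{prop.transv} gives a category $\cA'$ with $[\cA']=n$ and an isomorphism $v\colon U(k)^{\oplus n}\to U(\cA')$ with $v^*v=e^*e$. Now apply Proposition \ref{prop.complement} to the isometry $ev^{-1}$.
\end{proof}

\begin{example}\label{ex.split}
Let $C$ be a connected smooth projective complex curve of genus $g$. The Euler matrix of $\cO_C$ and the structure sheaf of a point is $\left(\begin{smallmatrix}1-g&1\\-1&0\end{smallmatrix}\right)$, which has determinant one. So we obtain a saturated category $\cN$ with $[C]=2+[\cN]$ and $\K_0(\cN)\cong\Pic^0(C)$.

Hochschild homology factors through $\mathsf M$. Hence $\HH_0(\cN)=0$, while $\HH_1(\cN)$ and $\HH_{-1}(\cN)$ have dimension $g$. The category $\cN$ is geometric by Corollary \ref{cor.geom}.
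\end{example}

\subsection{The kernel of the comparison map}\label{sub.main}

In this subsection, we prove Theorem \ref{main.K}.

\begin{theorem}\label{thm.K}
The kernel of $\disc\colon\Ker(k)\to\Disc(k)$ is exactly the set $\Ph(k)$ of classes of phantoms. This set is an ideal of $\KTV(k)$, and it contains $\Ker(k)^2$.
\end{theorem}

\begin{proof}
If $\cP$ is a phantom, then $U(0)\to U(\cP)$ is an isomorphism on which $\delta$ vanishes. So $\Ph(k)\subseteq\ker(\disc)$.

Conversely, let $\xi\in\ker(\disc)$. Write $\xi=[\cC]-[\cA]$, with an isomorphism $u\colon U(\cA)\to U(\cC)$. Then $\delta(u)=[a]+[a^*]=\delta(a)$ for an automorphism $a$ of some $U(\cB)$. Replacing $u$ by $u\oplus a^{-1}$ does not change $\xi$, so we may assume that $\delta(u)=0$. By Observation \ref{obs.K1}(3), after adding an identity morphism to $u$ we may assume that $u^*u$ is a product of transvections.

Proposition \ref{prop.transv} now gives a category $\cA'$ with $[\cA']=[\cA]$ and an isomorphism $v\colon U(\cA)\to U(\cA')$ with $v^*v=u^*u$. So $uv^{-1}\colon U(\cA')\to U(\cC)$ is an invertible isometry. By Proposition \ref{prop.complement}, we have $[\cC]=[\cA']+[\cP]$ with $U(\cP)=0$. That is, $\xi=[\cP]\in\Ph(k)$.

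In particular, $\Ph(k)$ is a subgroup. It is an ideal because the tensor product of a phantom with a saturated category is a phantom.

Finally, let $\xi=[\cC]-[\cA]\in\Ker(k)$, with an isomorphism $u$ as above. For saturated $\cB$, the element $\disc([\cB]\cdot\xi)$ is represented by the automorphism $1_{U(\cB)}\otimes u^*u$. Up to conjugation, this depends only on the isomorphism class of $U(\cB)$. So $\disc(\xi'\xi)=0$ for every $\xi'\in\Ker(k)$, and therefore $\xi'\xi\in\Ph(k)$.
\end{proof}

\subsection{Curves}\label{sub.curves}

In this subsection, we take $k=\CC$ and complete the proof of Theorem \ref{main.curves}. Curves are smooth and projective, but need not be connected.

\begin{notation}
For a curve $X$, the Jacobian $J_X$ is the subgroup of numerically trivial classes in $\K_0(X)$. We put $N_X:=\K_0(X)/J_X$. This is a free abelian group of rank twice the number of components, on which the Euler form has determinant one.

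A morphism $x\in\Hom(U(X),U(Y))=\K_0(X\times Y)$ induces homomorphisms
\[
x_N\colon N_X\longrightarrow N_Y\qquad\text{and}\qquad x_J\colon J_X\longrightarrow J_Y.
\]
By Grothendieck--Riemann--Roch, $x_J$ is the homomorphism of abelian varieties defined by the correspondence $c_1(x)$. The kernel defining $x^*$ is the transpose of $x^\vee\otimes\omega_X[1]$. Its first Chern class defines the transposed correspondence, so that
\[
(x^*)_J=(x_J)^\dagger,
\]
the adjoint with respect to the canonical principal polarizations.
\end{notation}

\begin{lemma}\label{lem.curves}
Let $X$ and $Y$ be curves.
\begin{enumerate}
\item The map $x\mapsto(x_N,x_J)$ is a surjection onto $\Hom(N_X,N_Y)\times\Hom(J_X,J_Y)$.
\item If $x_J=0$, then $x$ factors through some $U(k)^{\oplus m}$.
\item Any composite of three morphisms with $x_N=0$ and $x_J=0$ vanishes.
\end{enumerate}
Consequently, if $X$ and $Y$ have the same number of components, then every isomorphism $J_X\cong J_Y$ is induced by an isomorphism $U(X)\cong U(Y)$.
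\end{lemma}

\begin{proof}
Let $T\subseteq\K_0(X\times Y)$ be the image of $\K_0(X)\otimes\K_0(Y)$. It consists of the morphisms that factor through some $U(k)^{\oplus m}$, and these act as zero on Jacobians. It contains the classes of all points and of all exterior products of line bundles on components. So the filtration by codimension identifies $\K_0(X\times Y)/T$ with the group of divisorial correspondences, which is $\Hom(J_X,J_Y)$. This proves (2).

Since the Euler form is unimodular, it identifies $N_X\otimes N_Y$ with $\Hom(N_X,N_Y)$. This proves (1). It also shows that an element of $T$ with $x_N=0$ is a sum of exterior products, each having a numerically trivial factor. In a composite of three exterior products, both factors of the middle one enter through the Euler pairing. This proves (3).

For the last assertion, choose an isomorphism $N_X\cong N_Y$ as well. Use (1) to lift the pair of isomorphisms and their inverses. By (3), the two composites are unipotent.
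\end{proof}

\begin{theorem}\label{thm.nontrivial}
There are curves $C$ and $C'$ of genus two such that $U(C)\cong U(C')$ and $\disc([C']-[C])\neq0$.
\end{theorem}

\begin{proof}
Let $(J,\theta)$ be a principally polarized abelian surface with $\End(J)=\ZZ[\sqrt3]$, for instance a very general one with real multiplication by this ring \cite[Chapter 9]{BL04}. The fundamental unit $\varepsilon=2+\sqrt3$ is totally positive. So $\theta\circ\varepsilon$ is a second principal polarization; this source of examples is classical, see \cite{Lan87}.

Since $J$ is simple, $(J,\theta)$ and $(J,\theta\varepsilon)$ are the Jacobians of curves $C$ and $C'$ of genus two. By Lemma \ref{lem.curves}, the identity of $J$ lifts to an isomorphism $u\colon U(C)\to U(C')$. It satisfies $(u^*u)_J=\varepsilon$.

Put $L:=\QQ(\sqrt3)$. We will construct a homomorphism $\det_L\colon\Ktwo_1(\CC)\to L^\times$ such that
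\[
\det\nolimits_L[u^*u]=\varepsilon\qquad\text{and}\qquad\det\nolimits_L[a^*]=\det\nolimits_L[a]\quad\text{for all }a.
\]
This suffices, because $\varepsilon$ is not a square in $L$.

We work with rational coefficients. The map $\rho(x):=x_J$ is a surjective ring homomorphism $\End(U(C))_\QQ\to L$. It satisfies $\rho(x^*)=\rho(x)$, since the Rosati involution is trivial on $L$. For a saturated category $\cB$, consider the pairing
\[
\Hom(U(\cB),U(C))_\QQ\times\Hom(U(C),U(\cB))_\QQ\longrightarrow L,\qquad(g,f)\longmapsto\rho(gf).
\]
Let $V'(\cB)$ and $V(\cB)$ be the quotients of the two factors by the left and right kernels. These are $L$-vector spaces, and $V$ is an additive functor on $\mathsf M$ with $V(\Perf(C))=L$.

The space $V(\cB)$ is finite-dimensional. Indeed, if it has dimension at least $n$, then there are rational morphisms
\[
U(C)^{\oplus n}\xrightarrow{\ f\ }U(\cB)\xrightarrow{\ g\ }U(C)^{\oplus n}
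\]
such that $\rho(gf)$ is the identity matrix. By Lemma \ref{lem.curves}(2) and the vanishing of $\HH_1(k)$, the morphism $gf$ acts as the identity on $\HH_1(C)^{\oplus n}$. So $2n\leq\dim\HH_1(\cB)<\infty$.

We may therefore put $\det_L[a]:=\det(a\mid V(\cB))$ for an automorphism $a$ of $U(\cB)$. Then $\det_L[u^*u]=\varepsilon$.

The bijection $f\mapsto f^*$ induces an $L$-linear isomorphism $V(\cB)\cong V'(\cB)$. It carries left multiplication by $a$ to right multiplication by $a^*$. The latter is the transpose of left multiplication by $a^*$ on $V(\cB)$. So $\det_L[a^*]=\det_L[a]$.
\end{proof}

By Theorem \ref{thm.K}, this proves Theorem \ref{main.curves}(1). In the other direction, we find that modulo phantoms the class of a curve remembers no more of its polarization than a determinant.

\begin{theorem}\label{thm.trivial}
Let $X$ and $Y$ be curves with the same number of components. Let $\varphi\colon J_X\to J_Y$ be an isomorphism of abelian varieties such that $\varphi^\dagger\varphi$ has trivial class in $\K_1(\End(J_X))$. Then $[Y]-[X]$ is the class of a phantom.

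In particular, there are a curve $C$ of genus two and an elliptic curve $E$ such that $[C]+2-2[E]$ is the class of a phantom.
\end{theorem}

\begin{proof}
Lift $\varphi$ to an isomorphism $u\colon U(X)\to U(Y)$. By Theorem \ref{thm.K}, it suffices to show that $\delta(u)=0$.

By Lemma \ref{lem.curves}, the ring homomorphism
\[
\End(U(X))\longrightarrow\End(N_X)\times\End(J_X)
\]
is surjective, with nilpotent kernel $I$. The integer matrix $(u^*u)_N$ has determinant one, since the Euler forms on $N_X$ and $N_Y$ both do. So the image of $u^*u$ has trivial class in $\K_1$ of the quotient ring. Lifting elementary matrices, we find that $\delta(u)=[1+\nu]$ for a square matrix $\nu$ with entries in $I$.

By Lemma \ref{lem.curves}(2), we can write $\nu=yw$, where the composite passes through some $U(k)^{\oplus m}$. Since $\nu$ is nilpotent, so is the integer matrix $wy$. Therefore $[1+yw]=[1+wy]=0$.

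For the last assertion, let $E$ be the elliptic curve with $\End(E)=\ZZ[\sqrt{-2}]$. By Hayashida--Nishi \cite{HN65}, there is a curve $C$ of genus two with an isomorphism $\varphi\colon E\times E\cong J_C$ of unpolarized abelian varieties. Take $X:=E\sqcup E$ and $Y:=C\sqcup\PP^1$. Then $\varphi^\dagger\varphi$ is an invertible positive definite Hermitian matrix over $\ZZ[\sqrt{-2}]$, so it has determinant one. As this ring is Euclidean, $\varphi^\dagger\varphi$ is a product of elementary matrices. Since $[\PP^1]=2$, the claim follows.
\end{proof}

{\small
\begin{thebibliography}{MGS21}

\bibitem[BL04]{BL04} C.~Birkenhake and H.~Lange, \emph{Complex abelian varieties}, 2nd ed., Springer, 2004.

\bibitem[BLL04]{BLL04} A.~Bondal, M.~Larsen, and V.~Lunts, \emph{Grothendieck ring of pretriangulated categories}, Int. Math. Res. Not. (2004), no.~29, 1461--1495.

\bibitem[BLS16]{BLS16} D.~Bergh, V.~Lunts, and O.~Schn\"urer, \emph{Geometricity for derived categories of algebraic stacks}, Selecta Math. \textbf{22} (2016), 2535--2568.

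\bibitem[Efi23]{Efi23} A.~Efimov, \emph{Wall finiteness obstruction for DG categories}, arXiv preprint (2023).

\bibitem[GO13]{GO13} S.~Gorchinskiy and D.~Orlov, \emph{Geometric phantom categories}, Publ. Math. IH\'ES \textbf{117} (2013), 329--349.

\bibitem[HN65]{HN65} T.~Hayashida and M.~Nishi, \emph{Existence of curves of genus two on a product of two elliptic curves}, J. Math. Soc. Japan \textbf{17} (1965), 1--16.

\bibitem[HSS17]{HSS17} M.~Hoyois, S.~Scherotzke, and N.~Sibilla, \emph{Higher traces, noncommutative motives, and the categorified Chern character}, Adv. Math. \textbf{309} (2017), 97--154.

\bibitem[Kra24]{Kra24} J.~Krah, \emph{A phantom on a rational surface}, Invent. Math. \textbf{235} (2024), 1009--1018.

\bibitem[Lan87]{Lan87} H.~Lange, \emph{Abelian varieties with several principal polarizations}, Duke Math. J. \textbf{55} (1987), 617--628.

\bibitem[LS14]{LS14} V.~Lunts and O.~Schn\"urer, \emph{Smoothness of equivariant derived categories}, Proc. Lond. Math. Soc. \textbf{108} (2014), 1226--1276.

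\bibitem[LSZ26]{LSZ26} Y.~Liu, Y.~Shen, and Z.~Zhang, \emph{Cartan determinants in algebraic geometry}, arXiv:2609.29598.

\bibitem[Mat26]{Mat26} H.~Matsukawa, \emph{Higher noncommutative motives and higher K-theory}, arXiv:2611.07262.

\bibitem[MGS21]{MGS21} A.~Mazel-Gee and R.~Stern, \emph{A universal characterization of noncommutative motives and secondary algebraic K-theory}, arXiv:2104.04021.

\bibitem[Orl16]{Orl16} D.~Orlov, \emph{Smooth and proper noncommutative schemes and gluing of DG categories}, Adv. Math. \textbf{302} (2016), 59--105.

\bibitem[Orl20]{Orl20} D.~Orlov, \emph{Finite-dimensional differential graded algebras and their geometric realizations}, Adv. Math. \textbf{366} (2020), 107096.

\bibitem[Orl23]{Orl23} D.~Orlov, \emph{Smooth DG algebras and twisted tensor product}, arXiv:2305.19799.

\bibitem[Qui73]{Qui73} D.~Quillen, \emph{Higher algebraic K-theory I}, Lecture Notes in Math. 341, Springer, 1973, 85--147.

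\bibitem[Tab16]{Tab16} G.~Tabuada, \emph{A note on secondary K-theory}, Algebra Number Theory \textbf{10} (2016), 887--906.

\bibitem[Tab20]{Tab20} G.~Tabuada, \emph{Embedding of the derived Brauer group into the secondary K-theory ring}, J. Noncommut. Geom. \textbf{14} (2020), 773--788.

\bibitem[Tho97]{Tho97} R.~W.~Thomason, \emph{The classification of triangulated subcategories}, Compositio Math. \textbf{105} (1997), 1--27.

\bibitem[To\"e07]{Toe07} B.~To\"en, \emph{The homotopy theory of dg-categories and derived Morita theory}, Invent. Math. \textbf{167} (2007), 615--667.

\bibitem[TVa07]{TVa07} B.~To\"en and M.~Vaqui\'e, \emph{Moduli of objects in dg-categories}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{40} (2007), 387--444.

\bibitem[TV09]{TV09} B.~To\"en and G.~Vezzosi, \emph{Chern character, loop spaces and derived algebraic geometry}, Algebraic topology, Springer, 2009, 331--354.

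\end{thebibliography}
}

\end{document}
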